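\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newenvironment{thmthm}[2][Theorem]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}\hskip \labelsep {\bfseries #2}]}{\end{trivlist}}

\newcommand{\Q}{\ensuremath{\mathbb{Q}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Homeo}{Homeo}
\def\dfn#1{{\em #1}}

\title{Rational rotation numbers and the Euler class one conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Thurston's Euler class one conjecture fails for tight contact structures and for group actions on the circle. Every closed hyperbolic 3--manifold has a finite cover carrying an even class of dual Thurston norm one that is the Euler class of neither. We also give hyperbolic examples with first Betti number two in which an arbitrarily small proportion of the expected classes occur. The contact obstruction is a Bennequin bound for rational rotation numbers that does not involve the Thurston-Bennequin invariant.
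\end{abstract}

\maketitle

Tightness bounds the Euler class of a contact structure in two ways. For knots there is the Bennequin inequality, which Baker and Etnyre \cite{BE} extended to rationally null-homologous knots: a Legendrian knot $L$ with a rational Seifert surface $\Sigma$ of order $r$ satisfies
\begin{equation}\label{eq:BE}
\tb_\Q(L)+|\rot_\Q(L)|\leq -\frac1r\chi(\Sigma).
\end{equation}
For closed surfaces there is Eliashberg's inequality \cite{Eli}, which says that the Euler class has dual Thurston norm at most one. Equality in the Bennequin bound is understood for fibered knots \cite{BE} and for link types in $S^3$ \cite{IS}. In this paper we use rational rotation numbers to study equality in the second bound.

Let $M$ be a closed oriented hyperbolic 3--manifold. Write $x$ for the Thurston norm on $H_2(M;\R)$ and $x^*$ for the dual norm on $H^2(M;\R)$. A class in $H^2(M;\R)$ is \dfn{even} if it takes even values on $H_2(M;\Z)$. The Euler class of an oriented plane field is always even. Thurston \cite{Thu} proved that the Euler class $e$ of a taut foliation has $x^*(e)\leq 1$. His \dfn{Euler class one conjecture}, with the parity condition included, is the converse statement that every even class with $x^*=1$ is the Euler class of a taut foliation. Gabai showed that this holds for the vertices of the dual unit ball, see \cite{Gab, GY}, but Yazdi \cite{Yaz} and Gabai and Yazdi \cite{GY} found counterexamples in general.

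The same inequality is obeyed by tight contact structures, pseudo-Anosov flows, quasigeodesic flows and actions of $\pi_1(M)$ on the circle. Yazdi \cite{Yaz} asked whether the conjecture can be saved by allowing such structures. Sivek and Yazdi \cite{SY} gave evidence for the contact version by realizing the classes of \cite{Yaz} with tight contact structures. In the other direction, Liu \cite{Liu} used Floer homology to show that every closed hyperbolic 3--manifold has a finite cover in which the conjecture fails for weakly fillable contact structures. That argument does not reach tight structures, whose Floer invariants can vanish, and to our knowledge the questions for tight structures and for circle actions have remained open. We answer both negatively, with the same classes.

Call a class in $H^2(M;\R)$ \dfn{realized} if it is the real Euler class of a tight contact structure on $M$, positive or negative, or of a homomorphism $\pi_1(M)\to\Homeo^+(S^1)$.

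\begin{thmthm}{\ref{thm:virtual}}{\em
Let $M$ be a closed oriented hyperbolic 3--manifold and $n$ a positive integer. Some finite cover of $M$ has $n$ even classes of dual Thurston norm one, none of which is realized.
}\end{thmthm}

These classes also fail to come from taut foliations, pseudo-Anosov flows or quasigeodesic flows (Corollary~\ref{cor:flows}). When $b_1(M)=1$ every class of norm one is a vertex. As soon as $b_1(M)=2$, Gabai's theorem about vertices can be the whole truth.

\begin{thmthm}{\ref{thm:betti}}{\em
There is a closed oriented hyperbolic 3--manifold with $b_1=2$ that has ten even classes of dual norm one, of which only the six vertices of the dual ball are realized. For every $\epsilon>0$ there is one with $b_1=2$ in which the proportion of even classes of dual norm one that are realized is less than $\epsilon$.
}\end{thmthm}

Both results rest on a variant of Inequality~\eqref{eq:BE}. That inequality gives $|\rot_\Q|\leq-\frac1r\chi$ when $\tb_\Q\geq0$, but a knot type need not have such a representative. We show that this bound always holds for one representative, chosen independently of the surface. A \dfn{page} of a framed link is, roughly, a rational Seifert surface of negative Euler characteristic that approaches the link along its framing; see Section~\ref{sec:rot}.

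\begin{thmthm}{\ref{thm:bound}}{\em
Any oriented framed link in a tight contact 3--manifold is isotopic, as a framed link, to a Legendrian link $L$ such that
\[
|\rot_\Q(L,P)|\leq-\frac1r\chi(P)
\]
for every page $P$ of $L$, where $r$ is the order of $P$.
}\end{thmthm}

Here is how it is used. Suppose a knot has two pages $P_1,P_2$ of order three and a page $P_3$ of order one. If $e(\xi)$ is extremal on the closed surface $P_1-P_2$, the theorem determines $\rot_\Q(L,P_1)$. Since $\rot_\Q(L,P_3)$ is an integer, the value of $e(\xi)$ on $P_1-3P_3$ is then determined modulo three. The Thurston norm imposes no such congruence. For circle actions the same congruence comes from a rigidity theorem of Matsumoto \cite{Mat}.

Destabilizing a knot along boundary-parallel dividing arcs is a standard technique \cite{EH, Hon}, and maximizing the twisting of a 1--skeleton is an idea from \cite{CGH}. Our contribution is to extract an integrality obstruction from them. The passage to finite covers uses 2--complexes constructed by Sun \cite{Sun}, and follows his use of virtual retractions.

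Section~\ref{sec:rot} proves Theorem~\ref{thm:bound} and Section~\ref{sec:books} derives the obstruction. Sections~\ref{sec:betti} and~\ref{sec:covers} construct the manifolds, independently of each other. Section~\ref{sec:flows} discusses foliations and flows.

\section{Rational rotation numbers and the Bennequin bound}\label{sec:rot}

Throughout, $M$ is a closed connected oriented 3--manifold and contact structures are cooriented. A negative contact structure is a positive one on $-M$, so in this section we only consider positive ones.

\subsection{Pages}
Let $K$ be an oriented framed link in $M$. Let $P$ be a compact connected oriented surface, mapped smoothly to $M$ with its interior embedded in $M\setminus K$ and its boundary mapped to $K$. We call $P$ a \dfn{page of order $r$} for $K$ if
\begin{itemize}
\item each component of $K$ is covered by exactly $r$ boundary circles of $P$, each by an orientation preserving diffeomorphism,
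\item each component of $K$ has a neighborhood $S^1\times D^2$, inducing the given framing, that meets $P$ in the product of $S^1$ with $r$ radii, and
\item $\chi(P)<0$, and $P$ has positive genus if $r=1$.
\end{itemize}
Thus $P$ is a uniform rational Seifert surface as in \cite{BE}, except that $r$ need not be the homological order of $K$.

If $L$ is an oriented Legendrian link in $(M,\xi)$, its tangent vectors form a non-zero section of $\xi|_L$, which defines a relative Euler class $e(\xi,L)\in H^2(M,L;\Z)$. The \dfn{rational rotation number} of $L$ with respect to a page $P$ of order $r$ is
\[
\rot_\Q(L,P)=\frac1r\langle e(\xi,L),[P]\rangle\in\frac1r\Z .
\]
Suppose $P_1,\dots,P_s$ are pages of orders $r_1,\dots,r_s$ and $w_1,\dots,w_s$ are integers with $\sum r_iw_i=0$. Then $\sum w_iP_i$ is a cycle in $M$, and
\begin{equation}\label{eq:sum}
\Big\langle e(\xi),\sum w_iP_i\Big\rangle=\sum w_i\,r_i\rot_\Q(L,P_i).
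\end{equation}

\subsection{Convex surfaces}
Let $P$ be an embedded compact connected oriented surface with non-empty Legendrian boundary in $(M,\xi)$. Suppose the twisting of $\xi$ relative to $P$ is non-positive along each boundary circle. We use the following facts, due to Giroux \cite{Gir}, Kanda \cite{Kan} and Honda \cite{Hon}; all are explained in \cite{Hon}.
\begin{enumerate}
\item[(C1)] A $C^0$--small isotopy fixing $\partial P$ makes $P$ convex. We write $\Gamma$ for the dividing set and $P_\pm$ for the positive and negative regions.
\item[(C2)] A closed Legendrian curve $c\subset P$ has twisting $-\frac12\#(c\cap\Gamma)$ relative to $P$. The Euler number of $\xi|_P$ relative to the tangent field of $\partial P$ is $\chi(P_+)-\chi(P_-)$.
\item[(C3)] If $\xi$ is tight, no closed component of $\Gamma$ bounds a disk in $P$.
\item[(C4)] Let $c$ be a simple closed curve transverse to $\Gamma$ that is \dfn{non-isolating}, meaning that the boundary of each component of $P\setminus(\Gamma\cup c)$ meets $\Gamma$. Then $c$ can be made Legendrian by an isotopy of $P$, within any given neighborhood of $P$, that preserves convexity and the dividing set.
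\item[(C5)] If such a curve $c$ is disjoint from $\Gamma$, a further small isotopy (a fold) adds two dividing curves parallel to $c$.
\end{enumerate}
A \dfn{half-disk} is a component of $P\setminus\Gamma$ that is a disk bounded by one arc of $\Gamma$ and one arc of $\partial P$.

\begin{lemma}\label{lem:index}
Suppose $\xi$ is tight and $P$ is convex with $\chi(P)<0$. If $P$ has no half-disks then
\[
|\chi(P_+)-\chi(P_-)|\leq-\chi(P).
\]
\end{lemma}
\begin{proof}
For a component $R$ of $P\setminus\Gamma$ let $a(R)$ be the number of arc components of $\Gamma$ in its boundary, and set $\iota(R)=\chi(R)-\frac12a(R)$. This is positive only if $R$ is a disk with $a(R)\leq1$. Such disks are ruled out by (C3) and our hypotheses. So the sums $\iota_\pm$ of $\iota(R)$ over the components of $P_\pm$ are non-positive. Each arc of $\Gamma$ borders one positive and one negative region. Hence $\chi(P)=\iota_++\iota_-$ and $\chi(P_+)-\chi(P_-)=\iota_+-\iota_-$, and the inequality follows.
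\end{proof}

\subsection{The bound}
\begin{thm}\label{thm:bound}
Any oriented framed link in a tight contact 3--manifold is isotopic, as a framed link, to a Legendrian link $L$ such that
\[
|\rot_\Q(L,P)|\leq-\frac1r\chi(P)
\]
for every page $P$ of $L$, where $r$ is the order of $P$.
\end{thm}
\begin{proof}
Consider the framed Legendrian links in the given framed isotopy class for which the contact planes have non-positive twisting, relative to the framing, along every component. They exist by stabilization. Choose one, $L=L_1\cup\dots\cup L_k$, for which the sum of these twisting numbers is as large as possible. Write $-n_j$ for the twisting along $L_j$.

The component $L_j$ has a neighborhood $U_j=S^1\times D^2$, with coordinates $(\theta,u,v)$ inducing the given framing, on which $\xi$ is the kernel of
\[
\cos(n_j\theta)\,du-\sin(n_j\theta)\,dv\quad\text{if } n_j>0,\qquad du+v\,d\theta\quad\text{if } n_j=0.
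\]
In both cases the circles $S^1\times\{(u,0)\}$ are Legendrian and have twisting $-n_j$ relative to the product framing. There is also a non-zero section of $\xi|_{U_j}$ tangent to all of them, namely $\partial_\theta$ in the first case and $\partial_\theta-v\,\partial_u$ in the second.

Let $P$ be a page of order $r$. After an isotopy fixing $L$, it meets each $U_j$ in the product of $S^1$ with $r$ radii. Replace these radii by $r$ disjoint arcs that agree with them near $\partial D^2$, miss the origin, and end at distinct points of the $u$--axis. This gives an embedded surface $P'\cong P$ that is disjoint from $L$ and has Legendrian boundary. Each of its boundary circles in $U_j$ has twisting $-n_j$ relative to $P'$. Make $P'$ convex by (C1). The sections above and (C2) show that
\[
r\rot_\Q(L,P)=\chi(P'_+)-\chi(P'_-).
\]
By Lemma~\ref{lem:index} it is enough to show that $P'$ has no half-disks.

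Suppose it has one, $D$, cut off by an arc $\delta\subset\Gamma$ with endpoints on a boundary circle $c\subset U_j$. In particular $n_j\geq1$. We may assume that $\Gamma\neq\delta$. Indeed, if $r\geq2$ then a second boundary circle in $U_j$ also meets $\Gamma$. If $r=1$ and $\Gamma=\delta$, then $P'\setminus D$ contains a non-separating curve. This curve is non-isolating, and we enlarge $\Gamma$ by (C5).

Let $c'$ be the frontier in $P'$ of a small regular neighborhood of $c\cup D$. It is parallel to $c$ and meets $\Gamma$ in $2n_j-2$ points. If $n_j\geq 2$ then $c'$ meets $\Gamma$, so it is non-isolating. If $n_j=1$ then the region on one side of $c'$ touches $\delta$, and the region on the other side touches $\Gamma\setminus\delta$ because $P'$ is connected. So $c'$ is again non-isolating. Make $c'$ Legendrian by (C4), keeping $P'$ away from $L$. By (C2) its twisting relative to $P'$ is $-n_j+1\leq0$.

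The knot $L_j$ is isotopic to $c$ within $U_j$, and $c$ is isotopic to $c'$ along $P'$. These isotopies miss the other components of $L$, and they carry the framing of $L_j$ to the framing of $c'$ given by $P'$. Replacing $L_j$ by $c'$ therefore contradicts the choice of $L$.
\end{proof}

\section{Books of rational Seifert surfaces}\label{sec:books}

A \dfn{book} is a 2--complex $Y=K\cup P_1\cup\dots\cup P_s$, with $s\geq2$, of the following form. The \dfn{binding} $K$ is a non-empty finite union of disjoint oriented circles. Each \dfn{page} $P_i$ is a compact connected oriented surface with
\[
x_i:=-\chi(P_i)>0.
\]
It has an \dfn{order} $r_i\geq1$, and exactly $r_i$ of its boundary circles are attached to each component of $K$ by orientation preserving homeomorphisms. Pages of order one are required to have positive genus. Then
\[
H_2(Y;\Z)=\Big\{w=\sum w_iP_i \;:\; w_i\in\Z,\ \sum r_iw_i=0\Big\},
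\]
and we define a norm on $H_2(Y;\R)$ by
\[
\|w\|=\sum x_i|w_i|.
\]
An embedding of $Y$ in a 3--manifold is required to be smooth on the pages and to have the form $S^1\times(\text{radii})$ near each component of $K$. It determines a framing of $K$ for which the $P_i$ are pages in the sense of Section~\ref{sec:rot}.

Every book has an orientable \dfn{thickening} $N$. This is obtained from $K\times D^2$ by attaching the products $P_i\times I$ along disjoint longitudinal annuli.

\begin{lemma}\label{lem:thick}
A book $Y$ is aspherical. A thickening $N$ is irreducible, has incompressible boundary with components of genus at least two, and contains no incompressible torus.
\end{lemma}
\begin{proof}
Give each page a hyperbolic metric whose boundary circles are geodesics of length one, and attach the pages by isometries. Then $Y$ is locally CAT$(-1)$, so it is aspherical and $\pi_1(Y)$ contains no $\Z^2$. Each component of $\partial N$ is a closed hyperbolic surface made of copies of pages. It maps to $Y$ by a locally isometric embedding, so it is $\pi_1$--injective. Finally $N$ is irreducible, being a union of handlebodies along incompressible annuli.
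\end{proof}

\subsection{Flat circle bundles}
For a closed oriented surface $F$, let $\chi_-(F)$ be minus the total Euler characteristic of its non-spherical components. The Milnor--Wood inequality \cite{Wood} says that a flat oriented circle bundle over $F$ has Euler number at most $\chi_-(F)$ in absolute value. We recall the proof of its relative version.

\begin{lemma}\label{lem:MW}
Let $P$ be a compact connected oriented surface with non-empty boundary and $\chi(P)<0$. Given a flat oriented circle bundle over $P$ and a flat section over $\partial P$, the relative Euler number $t\in\Z$ satisfies $|t|\leq-\chi(P)$.
\end{lemma}
\begin{proof}
Let $P$ have genus $g$ and $b$ boundary circles. Since $\pi_1(P)$ is free, the holonomy lifts to the group of homeomorphisms of $\R$ that commute with integer translations. The translation number $\tau$ on this group is invariant under conjugation and satisfies $\tau(f^{-1})=-\tau(f)$ and $|\tau(fh)-\tau(f)-\tau(h)|\leq1$; see \cite{Ghys}. So a relation $f_1\cdots f_m=1$ with $m\geq2$ implies $|\sum\tau(f_i)|\leq m-2$.

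Up to sign, $t=\sum\tau(c_k)$, where $c_1,\dots,c_b$ are the lifted boundary holonomies. Write each commutator in the relation $\prod[a_i,b_i]\prod c_k=1$ as the product of $a_i$ and $b_ia_i^{-1}b_i^{-1}$, which have opposite translation numbers. We obtain $|t|\leq 2g+b-2$.
\end{proof}

We also need Matsumoto's theorem \cite{Mat}. If $F$ is a closed connected surface of genus at least two, then an action of $\pi_1(F)$ on $S^1$ with Euler number $\pm\chi(F)$ is semi-conjugate to a Fuchsian action. In particular every element acts with rotation number zero, and so has a fixed point.

\subsection{The norm of a book}
\begin{lemma}\label{lem:norm}
Let $Y$ be a book and $w\in H_2(Y;\Z)$.
\begin{enumerate}
\item If $Y$ is embedded in $M$, then $w$ is represented by an embedded closed surface $F_w$ made of annuli and $|w_i|$ parallel copies of each $P_i$. Each component contains a copy of a page, and $\chi_-(F_w)=-\chi(F_w)=\|w\|$. In particular $\|w\|$ is even.
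\item If a map from a closed oriented surface $F$ to $Y$ represents $w$, then $\chi_-(F)\geq\|w\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $|w_i|$ parallel copies of $P_i$ outside a neighborhood of $K$, oriented according to the sign of $w_i$. They meet the boundary of each solid torus of this neighborhood in longitudes, with equally many in each direction. Join an adjacent pair of oppositely directed longitudes by an annulus in the solid torus, and repeat with the remaining ones.

For (2), use the metrics from Lemma~\ref{lem:thick}. The unit tangent bundle of $P_i$ is a flat circle bundle with holonomy in $PSL_2(\R)$. The tangent field of $\partial P_i$ is a flat section, with relative Euler number $-x_i$. Reversing the orientation of the fibers changes this number to $x_i$. For either orientation, the holonomy around each boundary circle is a hyperbolic element of translation length one, and the section is given by its attracting fixed point. All such elements are conjugate in $PSL_2(\R)$. So for any signs $\epsilon_i$ these bundles and sections can be glued to give a flat bundle over $Y$ whose Euler class takes the value $\sum\epsilon_ix_iw_i$ on $w$. Let $\epsilon_i$ be the sign of $w_i$ and apply the Milnor--Wood inequality on $F$.
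\end{proof}

\subsection{Euler classes on a book}
Let $B(Y)\subset H^2(Y;\R)$ be the unit ball of the norm dual to $\|\cdot\|$. By the Hahn--Banach theorem it consists of the functionals
\begin{equation}\label{eq:box}
w\mapsto\sum t_iw_i,\qquad t_i\in\R,\quad |t_i|\leq x_i.
\end{equation}
The obstruction is that for Euler classes the $t_i$ can be taken to be integers.

\begin{thm}\label{thm:integral}
Let $Y$ be a book embedded in $M$, and let $e\in H^2(M;\R)$. Suppose that either
\begin{enumerate}
\item $e$ is the Euler class of a tight contact structure, positive or negative, or
\item $e$ is the Euler class of a homomorphism $\pi_1(M)\to\Homeo^+(S^1)$, and $|\langle e,w\rangle|=\|w\|$ for some non-zero $w\in H_2(Y;\Z)$.
\end{enumerate}
Then $e|_Y$ has the form~\eqref{eq:box} with every $t_i\in\Z$.
\end{thm}
\begin{proof}
In the first case, isotope $Y$ so that its binding is the Legendrian link $L$ of Theorem~\ref{thm:bound}. Set $t_i=r_i\rot_\Q(L,P_i)$ and use Equation~\eqref{eq:sum}.

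In the second case, the Milnor--Wood inequality is an equality on $F_w$, and hence on each component of $F_w$. Such a component contains a copy of a page, so it contains a curve freely homotopic to any given component of $K$. By Matsumoto's theorem the holonomy around each component of $K$ has a fixed point. Thus the flat bundle has a flat section over $K$. Let $t_i$ be the Euler number over $P_i$ relative to this section. These integers compute $e|_Y$, and $|t_i|\leq x_i$ by Lemma~\ref{lem:MW}.
\end{proof}

\subsection{Books with three pages}
Let $d_1,d_2,d_3$ be pairwise coprime odd positive integers. A book has \dfn{type} $(d_1,d_2,d_3)$ if it has three pages, with orders
\[
r_1=d_2d_3,\qquad r_2=d_1d_3,\qquad r_3=d_1d_2.
\]
We call a class in $H^2(Y;\R)$ even if it takes even values on $H_2(Y;\Z)$.

\begin{prop}\label{prop:hexagon}
Let $Y$ be a book of type $(d_1,d_2,d_3)$. Then $B(Y)$ is a hexagon with even vertices. It has a pair of opposite edges for each $k\in\{1,2,3\}$, and each of these edges contains exactly $d_kx_k+1$ even classes.

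Number the even classes on such an edge consecutively, as $a_0,a_1,\dots,a_{d_kx_k}$. If $Y$ is embedded in $M$ and $a_m$ is the restriction of a realized class in $H^2(M;\R)$, then $d_k$ divides $m$.
\end{prop}
\begin{proof}
The equation $\sum r_iw_i=0$ forces $d_i$ to divide $w_i$. Writing $w_i=d_iu_i$ identifies $H_2(Y;\Z)$ with $\{u\in\Z^3:\sum u_i=0\}$. In these coordinates $\|w\|=\sum\ell_i|u_i|$, where $\ell_i=d_ix_i$. Put $v_i=d_it_i$ in~\eqref{eq:box}. Then $B(Y)$ is the image of the box $\{|v_i|\leq\ell_i\}$ in $\R^3/\R(1,1,1)$, which is a hexagon. The value of a vertex on $w$ is $\sum\pm\ell_iu_i$. This has the same parity as $\|w\|$, so the vertices are even by Lemma~\ref{lem:norm}.

The edges correspond to the orderings $(i,j,k)$ of the indices. The edge for $(i,j,k)$ consists of the classes taking the maximal value $\ell_i+\ell_j$ on the cycle $d_iP_i-d_jP_j$. Each point of this edge has exactly one preimage in the box, and it has the form
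\[
v_i=\ell_i,\qquad v_j=-\ell_j,\qquad v_k=\ell_k-2m,\qquad 0\leq m\leq\ell_k .
\]
The point with $m=0$ is even, and $u_k$ takes every integer value on $H_2(Y;\Z)$. So the even points of the edge are those with $m\in\Z$.

Suppose that one of them is the restriction of a realized class. It is extremal on $d_iP_i-d_jP_j$, so Theorem~\ref{thm:integral} applies and shows that $v_k=d_kt_k$ is a multiple of $d_k$. Hence $d_k$ divides $2m$, and $d_k$ is odd.
\end{proof}

\section{Hyperbolic manifolds with small first Betti number}\label{sec:betti}

To use Proposition~\ref{prop:hexagon} we need manifolds whose Thurston norm agrees with the norm of a book.

\begin{prop}\label{prop:close}
Every book $Y$ embeds in a closed oriented hyperbolic 3--manifold $M$ so that $H_2(Y;\Z)\to H_2(M;\Z)$ is an isomorphism carrying $\|\cdot\|$ to the Thurston norm.
\end{prop}
\begin{proof}
Let $N$ be a thickening of $Y$ and $M_0=N\cup N'$ its double, which retracts onto $Y$. Choose a link $J$ in the interior of $N'$ whose components generate $H_1(N';\Q)$. By a theorem of Myers \cite{Mye} we may homotope $J$ so that its exterior $E$ in $N'$ is irreducible, has incompressible boundary, and contains no essential annuli or tori. Let $X=N\cup E$ be the exterior of $J$ in $M_0$. We obtain $M$ by Dehn filling $X$.

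{\em The manifold $X$ is hyperbolic.} By Lemma~\ref{lem:thick} the surface $\partial N$ is incompressible on both sides, so $X$ is irreducible with incompressible boundary. Isotope an essential torus or annulus in $X$ to meet $\partial N$ minimally. If it still meets $\partial N$, then its pieces in $E$ are essential annuli, which is impossible. So it lies in $N$ or in $E$, which is also impossible. By Thurston's hyperbolization theorem, the interior of $X$ has a complete hyperbolic metric of finite volume. Fix disjoint cusp neighborhoods in which to measure the lengths of slopes.

{\em Homology.} A class in $H_2(X;\Z)$ has zero intersection number with each component of $J$. So its image in $H_2(M_0,N;\Z)\cong H^1(N';\Z)$ vanishes, and its image in $H_2(M_0;\Z)$ comes from $H_2(N;\Z)$. The latter group injects, as $N$ is a retract of $M_0$. The kernel of $H_2(X;\Z)\to H_2(M_0;\Z)$ is generated by the boundary tori. It follows that $H_2(X;\Z)$ modulo the boundary tori is $H_2(Y;\Z)$. If the filling slopes are linearly independent in $H_1(X;\Q)$, the exact sequence of the pair $(M,X)$ shows that this quotient is also $H_2(M;\Z)$.

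There are independent slopes that are all as long as we like. Indeed, the kernel of $H_1(\partial X;\Q)\to H_1(X;\Q)$ is Lagrangian. Every Lagrangian subspace is complementary to a coordinate Lagrangian, that is, to one spanned by a meridian or longitude from each torus. So independence is the non-vanishing of a determinant that is multilinear in the slopes and not identically zero. Such a function cannot vanish on a product of infinite sets of slopes.

{\em The norm.} The norm $\|\cdot\|$ is linear on each of finitely many top-dimensional cones. Choose an integral class in the interior of each, and let $C$ bound the norms of these classes. Choose independent filling slopes, all of length at least $\ell>6C+6$, and long enough that $M$ is hyperbolic.

Lemma~\ref{lem:norm} gives $x(w)\leq\|w\|$ for all $w$. Let $w$ be one of the chosen classes, and represent it by an incompressible norm-minimizing surface $F\subset M$. Isotope $F$ to meet the filling solid tori in as few meridian disks as possible, say $m$. Then $F\cap X$ is essential. The total length of the boundary of an essential surface $G\subset X$ is at most $6|\chi(G)|$, by \cite{Ago00, Lac}. Hence $m\ell\leq6(C+m)$, which forces $m=0$.

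So $F$ lies in $X\subset M_0$, and the retraction to $Y$ gives a map $F\to Y$ representing $w$. By Lemma~\ref{lem:norm}, $x(w)=\chi_-(F)\geq\|w\|$. On each cone, then, the convex function $x$ is bounded above by a linear function and agrees with it at an interior point. So the two agree on the whole cone.
\end{proof}

\begin{thm}\label{thm:betti}
There is a closed oriented hyperbolic 3--manifold with $b_1=2$ that has ten even classes of dual norm one, of which only the six vertices of the dual ball are realized. For every $\epsilon>0$ there is one with $b_1=2$ in which the proportion of even classes of dual norm one that are realized is less than $\epsilon$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:close} to a book of type $(d_1,d_2,d_3)$. The dual ball of the resulting manifold is the hexagon $B(Y)$. By Proposition~\ref{prop:hexagon} its boundary contains exactly $2\sum d_ix_i$ even classes, and at most $2\sum x_i$ of them are realized. The vertices are Euler classes of taut foliations by Gabai's theorem \cite{Gab, GY}, and hence of tight contact structures \cite{ET, Bow, KR}.

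For the first statement, attach two pairs of pants and a once-punctured torus to a single circle. This book has type $(1,1,3)$ and $x_1=x_2=x_3=1$, so the two counts are ten and six. For the second, take $d_1,d_2,d_3$ to be distinct odd primes greater than $1/\epsilon$, and attach planar pages of the required orders to a single circle.
\end{proof}

In the first example, record a class by its values on $P_1-P_2$ and $P_1-3P_3$. The vertices of the dual ball are $\pm(2,-2)$, $\pm(2,4)$ and $\pm(0,4)$. The missing classes are $\pm(2,0)$ and $\pm(2,2)$.

The same method restricts the values that can occur just below Eliashberg's bound, even when $b_1=1$.

\begin{cor}
For every $n$ there is a closed oriented hyperbolic 3--manifold with $H_2(M;\Z)\cong\Z$, generated by a class $w$ with $x(w)>n$, on which no tight contact structure satisfies
\[
x(w)-n<|\langle e(\xi),w\rangle|<x(w).
\]
\end{cor}
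\begin{proof}
Apply Proposition~\ref{prop:close} to a book with two pages, of coprime orders $p,q>n$. Then $w=qP_1-pP_2$ and $x(w)=qx_1+px_2$. By Theorem~\ref{thm:integral}, the difference $x(w)-|\langle e(\xi),w\rangle|$ is a non-negative integer combination of $p$ and $q$.
\end{proof}

\section{Finite covers}\label{sec:covers}

We now find books in finite covers of an arbitrary closed hyperbolic 3--manifold. The input is the following theorem, which builds on the surfaces of Kahn and Markovic \cite{KM}.

\begin{thm}[Sun, 2015 \cite{Sun}]\label{thm:sun}
Let $M$ be a closed oriented hyperbolic 3--manifold and $m\geq2$. There is a $\pi_1$--injective map $X_m\to M$, where $X_m$ is obtained from a compact connected oriented surface $\Sigma$, with positive genus and non-empty boundary, by dividing each boundary circle by a rotation of order $m$.
\end{thm}

\begin{prop}\label{prop:cover}
Let $M$ be a closed oriented hyperbolic 3--manifold and $r_1,r_2,r_3$ positive integers. Some finite cover $M'$ of $M$ contains an embedded book $Y$, with three pages of orders $r_1,r_2,r_3$, for which there is a map $\rho\colon M'\to Y$ with $\rho|_Y$ homotopic to the identity.
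\end{prop}
\begin{proof}
By Agol's theorem \cite{Ago13} we may pass to a finite cover and assume that $\pi_1(M)$ is the fundamental group of a compact special cube complex. Then every geometrically finite subgroup is separable and is a retract of a subgroup of finite index \cite{HW}; see also \cite{AFW}. Apply Theorem~\ref{thm:sun} with $m=r_1+r_2+r_3$.

{\em A book covering $X_m$.} Let $P_i\to\Sigma$ be the $r_i$--fold cyclic cover dual to a non-separating simple closed curve. It is connected, has positive genus, and is trivial over $\partial\Sigma$. Identify each boundary circle $C$ of $\Sigma$ with $\R/m\Z$, respecting its orientation, so that its image in $X_m$ is $\R/\Z$. Altogether the $P_i$ have $m$ boundary circles over $C$, each a copy of $\R/m\Z$. Number them from $0$ to $m-1$, and attach the $j$th one to a new circle $K_C=\R/m\Z$ by $\theta\mapsto\theta+j$. The result is a book $Y_0$ with pages of orders $r_1,r_2,r_3$.

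The maps $P_i\to\Sigma$ and $K_C\to\R/\Z$ define a map $Y_0\to X_m$. The $m$ sheets of $Y_0$ at a point $\theta\in K_C$ come from the points $\theta-j\in C$, and these are exactly the points of $C$ lying over the image of $\theta$. So this map is a covering, and $H=\pi_1(Y_0)$ is a subgroup of $\pi_1(M)$.

The complex $Y_0$ is aspherical and $H_2(Y_0)$ has rank two. So $H$ has infinite index and is not a surface group. By the tameness and covering theorems, a finitely generated subgroup of $\pi_1(M)$ is either geometrically finite or a virtual fiber surface group \cite{AFW}. Thus $H$ is geometrically finite. Let $N$ be a compact core of $\mathbb H^3/H$, given by a neighborhood of the convex core.

{\em The core $N$ is a thickened book.} Let $N_0$ be a thickening of $Y_0$, and $f\colon N_0\to N$ a homotopy equivalence. By Lemma~\ref{lem:thick}, $N_0$ is irreducible with incompressible boundary. So $H$ is neither cyclic nor a non-trivial free product, and $N$ has incompressible boundary too. Since $m\geq3$, the characteristic submanifold of $N_0$ consists of the solid tori around the binding and the products $P_i\times I$. These are separated from one another by thickened annuli; see \cite{CM}.

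By Johannson's theorem \cite{Joh, CM}, we may homotope $f$ so that it restricts to a homotopy equivalence between the characteristic submanifolds and to a homeomorphism between the closures of their complements. A component in $N$ that corresponds to a solid torus has cyclic fundamental group. So it is a solid torus, and its frontier annuli are longitudinal because their cores generate this group. The component that corresponds to $P_i\times I$ has non-abelian free fundamental group, so it is an $I$--bundle whose vertical boundary is its frontier. The map $f$ induces a homotopy equivalence from $P_i$ to the base of this bundle that is a homeomorphism on the boundary. It is therefore homotopic to a homeomorphism.

Join the zero sections of the $I$--bundles to the cores of the solid tori. This gives an embedded book $Y\subset N$, with the same pages and orders as $Y_0$, onto which $N$ deformation retracts.

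{\em The cover.} Choose a subgroup of finite index in $\pi_1(M)$ that contains $H$ and retracts onto it. Since $H$ is separable, Scott's criterion \cite{Sco} gives a further subgroup of finite index, still containing $H$, such that $N$ embeds in the corresponding cover $M'$. Then $\pi_1(M')$ retracts onto $H=\pi_1(Y)$. As $Y$ is aspherical, this retraction is induced by a map $\rho$ as required.
\end{proof}

\begin{thm}\label{thm:virtual}
Let $M$ be a closed oriented hyperbolic 3--manifold and $n$ a positive integer. Some finite cover of $M$ has $n$ even classes of dual Thurston norm one, none of which is realized.
\end{thm}
\begin{proof}
Choose an odd integer $d>n$. Proposition~\ref{prop:cover} gives a cover $M'$ containing a book $Y$ of type $(1,1,d)$, together with a map $\rho\colon M'\to Y$. Let $a_0,a_1,\dots$ be the even classes on an edge of $B(Y)$ with $k=3$, numbered as in Proposition~\ref{prop:hexagon}. We show that $\rho^*a_1,\dots,\rho^*a_n$ have the required properties.

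These classes are even, and they are distinct because $\rho^*a_j$ restricts to $a_j$ on $Y$. For any closed oriented surface $F\subset M'$, Lemma~\ref{lem:norm} gives
\[
|\langle\rho^*a_j,[F]\rangle|=|\langle a_j,\rho_*[F]\rangle|\leq\|\rho_*[F]\|\leq\chi_-(F).
\]
Equality holds throughout for the surface $F_w$ with $w=P_1-P_2$. So $x^*(\rho^*a_j)=1$. Finally $d$ does not divide $j$ for $1\leq j\leq n$, so $\rho^*a_j$ is not realized, by Proposition~\ref{prop:hexagon}.
\end{proof}

Since $M$ may first be replaced by any finite cover, the examples can be taken to fiber over the circle \cite{Ago13}.

\section{Foliations and flows}\label{sec:flows}

The Euler class of a non-singular flow is that of its normal plane bundle.

\begin{cor}\label{cor:flows}
The unrealized classes of Theorems~\ref{thm:betti} and~\ref{thm:virtual} are not real Euler classes of cooriented taut foliations, pseudo-Anosov flows or quasigeodesic flows.
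\end{cor}
\begin{proof}
The tangent field of a taut foliation of a hyperbolic 3--manifold can be approximated by tight contact structures \cite{ET, Bow, KR}, and these have the same Euler class.

For a pseudo-Anosov or quasigeodesic flow, the orbit space of the lifted flow on $\widetilde M$ is a plane. It has a compactification to a closed disk $D$ to which the action of $\pi_1(M)$ extends, by Fenley \cite{Fen} in the first case and by Calegari \cite{Cal} and Frankel \cite{Fra} in the second. The projection to the orbit space defines a section of the disk bundle $(\widetilde M\times D)/\pi_1(M)$. It identifies the normal bundle of the flow with a fiberwise neighborhood of this section. So the Euler class of the flow is the Euler class of the action on $\partial D$.
\end{proof}

For taut foliations this gives a new proof that Thurston's conjecture is false \cite{GY, Yaz} and that it fails in a finite cover of every closed hyperbolic 3--manifold \cite{Liu}. The proof uses neither the fully marked surface theorem nor Floer homology.

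Our obstruction need not survive in a further finite cover, because passing to a cover of a page can clear the denominator of $t_i$. So we do not settle Yazdi's virtual form of the conjecture \cite{Yaz}, which asks whether each class of norm one becomes the Euler class of a taut foliation in some finite cover.

\end{document}
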